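\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{question}[theo]{Question}
\theoremstyle{definition}
\newtheorem{de}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{ex}[theo]{Example}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Dim}{\operatorname{Dim}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\tH}{\widehat{H}}
\title{Dimension functions of homotopy representations\\ and of invertible $G$-spectra.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
The dimensions of the fixed sets of a homotopy representation of a finite group $G$, or of an invertible $G$-spectrum, form a function on the subgroups of $G$. For nilpotent groups, the functions which occur stably are characterized by the Borel--Smith conditions. We determine them for every finite group. This completes the exact sequence of Fausk, Lewis and May for the Picard group of $G$-spectra. The answer involves a congruence for each elementary abelian section of odd order. We also characterize the dimension functions of the homotopy representations which have no fixed set of dimension two. The proof recovers the homology of a complex of permutation modules from its Brauer quotients.
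\end{abstract}
\par\noindent
{\it {\footnotesize A.M.S. subject classification: 55P91, 57S17, 20C10, 20C20.}}

\section{Introduction and preliminaries}
\subsection{Introduction}
Let $G$ be a finite group and let $C(G)$ be the group of integer valued functions on the conjugacy classes of subgroups of $G$. A \emph{homotopy representation} of $G$ is a $G$-CW-complex $X$ such that each fixed set $X^H$ has a finite dimension $d(H)-1$ and is homotopy equivalent to the sphere of that dimension. The empty set counts as $S^{-1}$. One calls $d\in C(G)$ the \emph{dimension function} of $X$. For the unit sphere $S(V)$ of a real representation, it is $\Dim V: H\mapsto \dim V^H$.

These complexes were introduced by tom Dieck and Petrie \cite{tDP}. They also give the invertible objects of the equivariant stable homotopy category $\Sp^G$. The geometric fixed points of an invertible $G$-spectrum are spheres $S^{d(H)}$, and Fausk, Lewis and May \cite{FLM} obtained an exact sequence
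\begin{equation}\label{flm}
0\longrightarrow \Pic(B(G))\longrightarrow \Pic(\Sp^G)\xrightarrow{\ \Dim\ } C(G),
\end{equation}
where $B(G)$ is the Burnside ring. This leaves a realization problem, which goes back to \cite{tDP}.

\begin{question}\label{q1}
What is the image of $\Dim$? Which elements of $C(G)$ are dimension functions of homotopy representations?
\end{question}

Swan \cite{SwanP} settled the case of free actions. For $p$-groups the answer is due to Dotzel and Hamrick \cite{DH}, and tom Dieck extended it to nilpotent groups \cite[III.5]{tD}. For these groups linear spheres suffice. For a general group they do not, as the computation of the rank of the image in \cite{tDP} shows. Bauer \cite{Bauer} studied the values of $d$ on subgroups of prime power order, and found congruences attached to metacyclic sections. Krause \cite{Krause} described invertible $G$-spectra by gluing data in stable module categories, and analysed these data completely for $G=A_5$. As far as we know, no description of the image for all finite groups has been given.

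For $d\in C(G)$, $H\leqslant G$ and $g\in N_G(H)$, put
\[ w_H(g)=(-1)^{d(H)-d(\langle H,g\rangle)}. \]

\begin{de}\label{adm}
The function $d\in C(G)$ is \emph{admissible} if the following conditions hold for all $H\trianglelefteq L\leqslant G$ and all primes $p$.
\begin{itemize}
\item[(A1)] The map $w_H:N_G(H)\to\{\pm1\}$ is a homomorphism.
\item[(A2)] If $L/H\cong C_p\times C_p$, then $d(H)-d(L)=\sum_{H<T<L}\big(d(T)-d(L)\big)$.
\item[(A3)] If $L/H\cong Q_8$ has centre $T/H$, then $4$ divides $d(H)-d(T)$.
\item[(A4)] If $p$ is odd, $L/H$ is a nontrivial elementary abelian $p$-group, and $g\in N_G(H)\cap N_G(L)$, then
\[ w_H(g)\,w_L(g)=\prod_T a_T^{\,(d(T)-d(L))/2}\qquad\text{in }\F_p^\times. \]
Here $T$ runs through representatives of the $\langle g\rangle$-orbits of subgroups of index $p$ in $L$ which contain $H$. If the orbit of $T$ has length $t$, then $a_T\in\F_p^\times$ is the scalar by which conjugation by $g^t$ acts on $L/T$.
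\end{itemize}
\end{de}

The exponents in (A4) are integers, because (A1) makes $w_T$ trivial on $L$. The admissible functions form a subgroup $C_a(G)$ of $C(G)$. Our answer to Question \ref{q1} reads as follows.

\begin{theo}\label{main}
For every finite group $G$ the following statements hold.
\begin{enumerate}
\item The image of $\Dim$ is $C_a(G)$. So there is a split exact sequence
\[ 0\longrightarrow \Pic(B(G))\longrightarrow \Pic(\Sp^G)\longrightarrow C_a(G)\longrightarrow 0. \]
Moreover $C_a(G)$ is the group of differences of dimension functions of homotopy representations.
\item Let $d\in C(G)$ be a non-negative function which does not take the value $3$. Then $d$ is the dimension function of a homotopy representation if and only if it is admissible and satisfies:
\begin{itemize}
\item[\rm(U1)] if $H\leqslant K$, then $d(H)\geqslant d(K)$;
\item[\rm(U2)] if $H\leqslant K\cap L$ and $d(H)=d(K)=d(L)$, then $d(\langle K,L\rangle)=d(H)$;
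\item[\rm(U3)] if $H\leqslant K$ and $d(H)=d(K)$, and if $H\trianglelefteq P\leqslant N_G(K)$ with $P/H$ of prime power order, then $d(P)=d(PK)$.
\end{itemize}
\end{enumerate}
\end{theo}

The first statement has no exception. The second says nothing about fixed sets of dimension two. As in the definition above, the complexes we construct are finite dimensional but need not be finite.

Conditions (A2) and (A3) are classical. Condition (A1) is Yoshida's criterion for $(-1)^d$ to be a unit of $B(G)$ \cite{Yoshida}, and (U1) and (U2) appear in \cite{Laitinen,HY}. For $|L/H|=p$, condition (A4) is a congruence of the kind found in \cite{Bauer,Krause}. Sections of higher rank give further obstructions (Example \ref{ex36}).

The method is suggested by Rognerud's work on $p$-local Mackey algebras \cite{Rognerud}, which builds on \cite{TW,Bouc}. There, a projective Mackey functor is handled through a single $p$-permutation module. Its local pieces are the Brauer quotients of this module, and its behaviour in characteristic zero is read from the characters of their lifts \cite[Lemma 3.4 and Proposition 3.5]{Rognerud}. The cellular chains of a $G$-complex are permutation modules, and their Brauer quotients are the chains of the fixed sets. We use this dictionary in the opposite direction. Starting from the Brauer quotients, whose homology is prescribed by $d$, we recover the homology at the trivial subgroup: first modulo $p$, then over $\Z_p$ by a character computation, and finally over $\Z$.

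In Section 2 we recall what is needed on homotopy representations. In Section 3 we carry out this computation, which also shows that the conditions are necessary. In the last section we construct the complexes and give examples. The construction attaches cells one orbit type at a time, as in \cite{SwanP,tDP,HPY,HY,Krause}. Our contribution is that the obstruction met at each step vanishes for admissible functions.

\paragraph{Notation:} We write $\overline N_G(H)=N_G(H)/H$. When a prime $p$ is fixed, $k=\F_p$ and $\Z_p$ is the ring of $p$-adic integers. A \emph{lattice} for a finite group $W$ is a $\Z W$-module which is free of finite rank over $\Z$. A homomorphism $w:W\to\{\pm1\}$ defines a lattice $\Z^w$ of rank one. Tate cohomology is denoted by $\tH^*$.

For a CW-complex $Z$, let $cZ$ be the cone on $Z$, which is a point if $Z$ is empty. We put $h_*(Z)=H_*(cZ,Z)$, and likewise in cohomology. So $h_*(S^{d-1})$ is $\Z$ in degree $d$, for all $d\geqslant0$.

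\section{Basic results on homotopy representations.}

\begin{de}
A \emph{generalized homotopy representation} of $G$ with dimension function $d$ is a finite dimensional $G$-CW-complex $X$ such that $X^H\simeq S^{d(H)-1}$ for all $H\leqslant G$.
\end{de}

For a $p$-group $S$, a function $d\in C(S)$ is a \emph{Borel--Smith function} if it satisfies (A2) and (A3), and if $d(H)-d(T)$ is even whenever $T/H$ has odd prime order, or is the subgroup of order $2$ of a cyclic section $L/H$ of order $4$. These parity conditions follow from (A1). So an admissible function restricts to a Borel--Smith function on each $p$-subgroup.

\begin{theo}[{\cite{DH}, \cite[III.5]{tD}}]\label{DH}
Let $S$ be a $p$-group. The dimension function of a generalized homotopy representation of $S$ is a Borel--Smith function. Every Borel--Smith function is of the form $\Dim V-\Dim V'$ for real representations $V$ and $V'$ of $S$.
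\end{theo}

\begin{theo}[\cite{FLM}]\label{FLM}
Up to equivalence, the invertible $G$-spectra are the spectra $S^{-V}\wedge\Sigma^\infty A$, where $V$ is a real representation and $A$ is a finitely dominated based $G$-CW-complex all of whose fixed sets are homotopy equivalent to spheres.
\end{theo}

A finitely dominated $G$-CW-complex is $G$-homotopy equivalent to a finite dimensional one, namely a mapping telescope. In the other direction, homotopy representations are finitely dominated \cite[Section 20]{Luck}.

We use two more standard facts. The first is the criterion of Nakayama and Rim \cite[VI.8]{Brown}: a $\Z W$-lattice $M$ is projective if $\tH^*(S,M)=0$ for a Sylow subgroup $S$ at each prime. The second follows by induction from the case of two subcomplexes.

\begin{lemma}\label{union}
Let $Y_1,\dots,Y_r$ and $A$ be subcomplexes of a CW-complex. Consider one of the following properties of a subcomplex $Y$: it has finitely generated homology; it has the homotopy type of a finite complex; $H_*(Y,Y\cap A)=0$. If every intersection of one or more of the $Y_i$ has this property, then so does their union.
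\end{lemma}

The next lemma is a known form of the Lefschetz formula (see \cite{BrownE}). We include the proof since our complexes are infinite.

\begin{lemma}\label{lef}
Let $\langle g\rangle$ be a finite cyclic group and let $Z$ be a finite dimensional $\langle g\rangle$-CW-complex. Suppose that $Z^C$ has finitely generated homology for all $C\leqslant\langle g\rangle$. Then
\[ \sum_i(-1)^i\operatorname{tr}\big(g,h_i(Z;\mathbb Q)\big)=\sum_i(-1)^i\dim h_i(Z^{\langle g\rangle};\mathbb Q). \]
\end{lemma}
\begin{proof}
Let $Z^{>C}$ be the union of the $Z^{C'}$ for $C'>C$. It has finitely generated homology by Lemma \ref{union}. Filtering $Z$ by orbit types, we see that the difference of the two sides is, up to sign, the sum of the Lefschetz numbers of $g$ on the pairs $(Z^C,Z^{>C})$ with $C\neq\langle g\rangle$.

The chain complex of such a pair is a bounded complex of free $\Z[\langle g\rangle/C]$-modules with finitely generated homology. So it is homotopy equivalent to a bounded complex of finitely generated projective modules. These modules are rationally free by Swan's theorem \cite{SwanI}, hence $g$ has trace zero on them.
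\end{proof}

\begin{lemma}\label{equal}
Let $A\subseteq B$ be CW-complexes of dimension $n$, both homotopy equivalent to $S^n$. Then $H_*(B,A)=0$, and every reduced $n$-cycle of $B$ lies in $A$.
\end{lemma}
\begin{proof}
We may assume $n\geqslant0$. The groups $\widetilde H_n(A)\subseteq\widetilde H_n(B)$ are the groups of reduced $n$-cycles. Both are infinite cyclic, and their quotient embeds in the free abelian group $C_n(B,A)$. So they are equal.
\end{proof}

\begin{prop}\label{necU}
The dimension function of a homotopy representation $X$ satisfies {\rm(U1)}, {\rm(U2)} and {\rm(U3)}.
\end{prop}
\begin{proof}
Condition (U1) follows from $X^K\subseteq X^H$. Condition (U2) is clear if $X^H$ is empty. Otherwise, Lemma \ref{equal} shows that the fundamental cycle of $X^H$ lies in $X^K\cap X^L=X^{\langle K,L\rangle}$, which therefore has the same dimension as $X^H$. In (U3), the $p$-group $P/H$ acts on the acyclic pair $(X^H,X^K)$. By Smith theory the fixed pair $(X^P,X^{PK})$ is acyclic modulo $p$, so $d(P)=d(PK)$.
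\end{proof}

\section{Homology of equivariant Moore complexes}

In this section $W$ is a finite group. In the applications it will be $\overline N_G(H)$. Note that if $d\in C(G)$ is admissible, then $K/H\mapsto d(K)$ is an admissible function for $\overline N_G(H)$.

\begin{de}Let $d\in C(W)$. A \emph{Moore complex of type $d$} is a finite dimensional $W$-CW-complex $Z$ such that $Z^K\simeq S^{d(K)-1}$ for all $K\neq1$, and such that $h_*(Z)$ is a lattice $M(Z)$ concentrated in degree $d(1)$.
\end{de}

\subsection{Brauer construction and restriction to $p$-subgroups.}
Let $S$ be a $p$-group. The Brauer quotient of a $kS$-module $U$ at $P\leqslant S$ is the $k\overline N_S(P)$-module
\[ U[P]=U^P\Big/\sum_{Q<P}t_Q^P(U^Q), \]
where $t_Q^P$ is the relative trace. For any $S$-set $\Omega$, finite or not, we have $(k\Omega)[P]\cong k\Omega^P$. It follows that the Brauer construction commutes with tensor products of permutation modules, and with duals of finitely generated ones. It sends the cellular chain complex of $Z$ to that of $Z^P$.

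For finitely generated modules, results close to the next two statements are found in \cite{Bouc,Yalcin,Miller}.

\begin{lemma}\label{brauer}
Let $S\neq1$ be a $p$-group and let $C$ be a bounded complex of permutation $kS$-modules. Suppose that the homology of $C[P]$ is concentrated in degree $0$ for all $P\leqslant S$, and has dimension one for $P\neq1$. Then $H_0(C)$ is the direct sum of $k$ and a free module.
\end{lemma}
\begin{proof}
The modules $k[S/P]$ are indecomposable. So the category of permutation $kS$-modules is equivalent to the category of projective modules over the cohomological Mackey algebra $\operatorname{End}_{kS}(\bigoplus_P k[S/P])$. This algebra is finite dimensional. Up to homotopy, we may therefore assume that $C$ is minimal: its terms are direct sums of modules $k[S/P]$, and no component of the differential between two such summands is invertible.

Only the trivial summands contribute to $C[S]$, and the differential of $C[S]$ is zero by minimality. So $C$ has exactly one summand $k$, and it is in degree $0$. If there is no other summand, we are done. Otherwise choose $P<S$ of maximal order such that $k[S/P]$ occurs in $C$, and put $Q=\overline N_S(P)$. We have $Q\neq1$.

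The complex $C[P]$ consists of one copy of $k$ in degree $0$, and of one copy of $kQ$ for each summand of $C$ isomorphic to $k[S/P]$. A non-invertible endomorphism of $k[S/P]$ is nilpotent, and so is its Brauer quotient. Consequently, each component of the differential of $C[P]$ which starts at a copy of $kQ$ kills its socle. Each component which ends at a copy of $kQ$ has image in its radical.

If the top degree of $C[P]$ were positive, the socle of the top term would give nonzero homology in that degree. If the bottom degree were negative, the differential would not be onto the bottom term. Hence $C[P]$ is concentrated in degree $0$, where it is the sum of $k$ and a nonzero free $kQ$-module. By the hypothesis on dimensions $P=1$, and the result follows.
\end{proof}

\begin{prop}\label{sylow}
Let $Z$ be a Moore complex of type $d$. Let $S\neq1$ be a $p$-subgroup of $W$ on which $d$ is a Borel--Smith function. Then $k\otimes M(Z)$ is, as a $kS$-module, the direct sum of $k$ and a free module.
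\end{prop}
\begin{proof}
By Theorem \ref{DH}, we can write $d=\Dim V-\Dim V'$ on the subgroups of $S$. Choose finite $S$-CW-structures on $S(V)$ and $S(V')$. Write $D(Y)$ for the cellular complex $C_*(cY,Y;k)$, and put
\[ C=D(Z)\otimes D(S(V'))\otimes D(S(V))^*. \]
The complex $C[P]$ is the analogous product for the $P$-fixed sets. By the K\"unneth formula its homology is concentrated in degree $d(P)+\dim V'^P-\dim V^P=0$, and has dimension one if $P\neq1$. Since one-dimensional $kS$-modules are trivial, $H_0(C)\cong k\otimes M(Z)$. Now apply Lemma \ref{brauer}.
\end{proof}

\subsection{Euler classes and the action of normalizers.}
The next proof follows Borel's factorization of the Euler class of an elementary abelian group acting on a sphere, and keeps track of the normalizer.

\begin{lemma}\label{euler}
Let $Z$ be a Moore complex of type $d$, let $p$ be odd, and let $U=\Hom(M(Z),k)$. Let $E\neq1$ be an elementary abelian $p$-subgroup of $W$ on which $d$ is a Borel--Smith function. Then $\tH^0(E,U)$ has dimension one, and an element $g\in N_W(E)$ acts on it by the scalar
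\[ w_E(g)\prod_T a_T^{-m_T},\qquad m_T=\frac{d(T)-d(E)}{2}, \]
where $T$ and $a_T$ are as in {\rm(A4)} for the section $E/1$.
\end{lemma}
\begin{proof}
Let $R=H^*(E,k)$. The Bocksteins of the linear forms on $E$ generate a polynomial subring $A\cong\operatorname{Sym}(\Hom(E,k))$. The ring $R$ is free over $A$, and $A$ maps isomorphically onto the quotient of $R$ by its nilradical. We write $\bar e\in A$ for the image of $e\in R$. For each subgroup $T$ of index $p$ in $E$, let $\lambda_T\in A$ correspond to a linear form with kernel $T$. Finally, let $h_E^*(Y)=H_E^*(cY,Y;k)$ denote Borel cohomology.

$1.$ The cohomology $h^*(Z;k)=U$ is concentrated in one degree. So there are isomorphisms $h_E^{i+d(1)}(Z)\cong H^i(E,U)$, compatible with the actions of $R$ and of $g$. By Proposition \ref{sylow}, the $kE$-module $U$ is the sum of $k$ and a free module. Hence $\tH^0(E,U)$ has dimension one, and
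\[ h_E^*(Z)=Ru\oplus I, \]
where $u\in U^E$ represents a generator of $\tH^0(E,U)$ and $I=t_1^E(U)$. The classes of positive degree in $R$ annihilate $I$.

Similarly, $h_E^*(Z^E)$ is a free $R$-module on a generator $u_E$ of degree $d(E)$. Restriction to $Z^E$ kills $I$ and sends $u$ to $eu_E$, for some $e\in R$ of degree $d(1)-d(E)$. By the localization theorem \cite[III.3]{tD}, this restriction becomes an isomorphism when all the $\lambda_T$ are inverted. So $e$ is not nilpotent, that is, $\bar e\neq0$.

$2.$ We claim that $\bar e$ is a nonzero scalar multiple of $\prod\lambda_T^{m_T}$, the product being over all subgroups of index $p$. If $|E|=p$, this is clear from the degree of $e$.

In general, apply the case of order $p$ to the action of $E/T$ on the sphere $Z^T$, and inflate to $E$. We find that $m_T\geqslant0$, and that the image of $h_E^*(Z^T)$ in $h_E^*(Z^E)$ is $R\lambda_T^{m_T}u_E$. Since $Z^E\subseteq Z^T\subseteq Z$, the polynomial $\bar e$ is divisible by each $\lambda_T^{m_T}$, and so by their product.

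Moreover $d(1)-d(E)=\sum 2m_T$. Indeed this formula is clear for $d=\Dim V$, so it holds for Borel--Smith functions by Theorem \ref{DH}. The degrees agree, which proves the claim.

$3.$ Let $g$ act on $\tH^0(E,U)$ by $\alpha$, so that $gu\in\alpha u+I$. Lemma \ref{lef}, applied to $Z^E$, gives $gu_E=w_E(g)u_E$. Restriction commutes with $g$, so $\alpha\bar e=w_E(g)\,g(\bar e)$.

If the orbit of $T$ has length $t$, then $g^t\lambda_T=a_T^{-1}\lambda_T$. So $g$ multiplies the product $\prod_{i=0}^{t-1}g^i\lambda_T$ by $a_T^{-1}$. By the claim, $g$ multiplies $\bar e$ by the product of the $a_T^{-m_T}$ over the orbits.
\end{proof}

\begin{coro}\label{nec}
The dimension function of a generalized homotopy representation $X$ of $G$ is admissible.
\end{coro}
\begin{proof}
By Lemma \ref{lef}, an element $g\in N_G(H)$ acts on $h_{d(H)}(X^H)\cong\Z$ by $w_H(g)$. This gives (A1). Conditions (A2) and (A3) follow from Theorem \ref{DH} for the action of $L/H$ on $X^H$. Finally, $X^H$ is a Moore complex for $\overline N_G(H)$, with lattice $\Z^{w_H}$. Lemma \ref{euler} with $E=L/H$ gives $w_H(g)=w_L(g)\prod_Ta_T^{-m_T}$, which is (A4).
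\end{proof}

\subsection{The integral lattice.}
In the second step below we study a module which is stably trivial on a Sylow subgroup through the action of normalizers on $\tH^0$. This idea is used for endotrivial modules in \cite{Grodal}.

\begin{prop}\label{lattice}
Let $d\in C(W)$ be admissible, let $w=w_1$, and let $Z$ be a Moore complex of type $d$. Then there is a projective lattice $Q$ such that
\[ M(Z)\oplus\Z W\cong\Z^w\oplus Q. \]
\end{prop}
\begin{proof}
Put $N=\Hom(M(Z),\Z^w)$. Let $p$ be a prime which divides $|W|$.

$1.$ Let $P\neq1$ be a $p$-subgroup of $W$. By Proposition \ref{sylow}, we have $k\otimes N\cong k\oplus(kP)^r$. Lift the inclusion of the free summand to a map $(\Z_pP)^r\to\Z_p\otimes N$. This map is split injective over $\Z_p$, hence over $\Z_pP$. Its complement has rank one, so it is given by a character $\epsilon$ of $P$.

For $1\neq g\in P$, the value $\epsilon(g)$ is the trace of $g$ on $N$. By Lemma \ref{lef}, the trace of $g^{-1}$ on $M(Z)$ is $(-1)^{d(1)-d(\langle g\rangle)}=w(g)$. So $\epsilon(g)=w(g)^2=1$, and
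\begin{equation}\label{local}
\Z_p\otimes N\cong\Z_p\oplus(\Z_pP)^r\qquad\text{as $\Z_pP$-modules.}
\end{equation}
In particular $\tH^0(P,N)\cong\Z/|P|$, and restriction to any subgroup of $P$ is surjective on $\tH^0$.

$2.$ We show that every $g\in N_W(P)$ acts trivially on $\tH^0(P,N)$. It suffices to treat $p$-elements and $p'$-elements. If $g$ is a $p$-element, then every class is restricted from the $p$-group $\langle P,g\rangle$, so it is fixed by $g$.

If $g$ is a $p'$-element, it acts by a unit of $\Z/|P|$ of order prime to $p$. It is enough to see that this unit is $1$ modulo $p$, which is automatic for $p=2$. For odd $p$, let $E$ be the subgroup of the centre of $P$ generated by its elements of order $p$. Then $g$ normalizes $E$, and the map
\[ \tH^0(P,N)\longrightarrow\tH^0(E,k\otimes N)\cong k \]
is surjective and commutes with $g$. We have $k\otimes N\cong U\otimes\Z^w$, with $U$ as in Lemma \ref{euler}. So $g$ acts on the target by $w(g)w_E(g)\prod_Ta_T^{-m_T}$. This scalar is $1$ by (A4).

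$3.$ Let $S$ be a Sylow $p$-subgroup. Choose a generator $u_S$ of $\tH^0(S,N)$, and write $u_P$ for its restriction to $P\leqslant S$. Suppose that $1\neq P\leqslant S$ and ${}^xP\leqslant S$. By Alperin's fusion theorem \cite{Alperin}, we can write $x=x_s\cdots x_1$ with $x_i\in N_W(P_i)$, where $P_i\leqslant S$ contains ${}^{x_{i-1}\cdots x_1}P$. Each $x_i$ fixes $u_{P_i}$ by the second step. Hence $x\cdot u_P=u_{{}^xP}$.

So $u_S$ is a stable element in the sense of Cartan and Eilenberg. It is therefore the restriction of a class in the $p$-primary part of $\tH^0(W,N)$.

$4.$ Add these classes over all primes, and represent the sum by $u\in N^W$. For each of the chosen Sylow subgroups $S$, the first coordinate of $u$ in (\ref{local}) is a unit. So $u:\Z\to N$ induces an isomorphism on $\tH^*(S,-)$. Consider the map
\[ \Z\longrightarrow N\oplus\Z W,\qquad 1\longmapsto\Big(u,\sum_{x\in W}x\Big). \]
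It is injective, and its cokernel $Q'$ is a lattice with $\tH^*(S,Q')=0$ for all these $S$. Hence $Q'$ is projective and $N\oplus\Z W\cong\Z\oplus Q'$. It remains to apply the functor $\Hom(-,\Z^w)$.
\end{proof}

\section{Realization of admissible functions.}
We first construct homotopy representations. The description of the Picard group then follows by adding a large linear sphere.

\subsection{Homotopy representations.}

\begin{theo}\label{real}
Let $d\in C(G)$ be a non-negative admissible function which satisfies {\rm(U1)}, {\rm(U2)} and {\rm(U3)}, and does not take the value $3$. Then $d$ is the dimension function of a homotopy representation.
\end{theo}
\begin{proof}
We start from the empty complex and treat the conjugacy classes of subgroups by decreasing order. Suppose that we have a $G$-CW-complex $X$ whose isotropy groups have all been treated, such that for each treated subgroup $K$ the fixed set $X^K$ has dimension $d(K)-1$ and is homotopy equivalent to $S^{d(K)-1}$. Let $H$ belong to the next class, and put
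\[ n=d(H)-1,\qquad W=\overline N_G(H),\qquad w=w_H,\qquad Y=X^H=\bigcup_{K>H}X^K. \]
Attaching free $W$-cells to $Y$ amounts to attaching cells of type $G/H$ to $X$. This does not change the fixed sets of the treated subgroups. So we must turn $Y$, by attaching free cells, into an $n$-dimensional complex homotopy equivalent to $S^n$.

By Lemma \ref{union}, the complex $Y$ has the homotopy type of a finite complex. If $n=-1$, then $Y$ is empty by (U1) and there is nothing to do. Let $F_\infty$ be the free $\Z W$-module of countably infinite rank. Recall that $Q\oplus F_\infty\cong F_\infty$ for every projective lattice $Q$.

\medskip\noindent
\emph{First case: $d(K)<d(H)$ for all $K>H$.} Then $\dim Y\leqslant n-1$.

Suppose that $n\geqslant3$. Attach finitely many free cells of dimension at most $n-1$ to make $Y$ $(n-2)$-connected. Then $M'=H_{n-1}(Y)$ is a lattice, and its elements are represented by maps from $S^{n-1}$ by the Hurewicz theorem. Let $Z$ be an auxiliary complex obtained by killing $M'$ with finitely many free $n$-cells. It is a Moore complex of type $K/H\mapsto d(K)$, and there is an exact sequence
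\[ 0\longrightarrow M(Z)\longrightarrow F\longrightarrow M'\longrightarrow0 \]
with $F$ free of finite rank. The element $\sum_{x\in W}w(x)x$ gives a second exact sequence of lattices
\[ 0\longrightarrow\Z^w\longrightarrow\Z W\longrightarrow J\longrightarrow0. \]
By Proposition \ref{lattice}, the left terms become isomorphic after adding projective lattices. By Schanuel's lemma, applied to the dual sequences, so do the right terms. Hence $M'\oplus F_\infty\cong J\oplus F_\infty$, and there is an exact sequence
\[ 0\longrightarrow\Z^w\longrightarrow\Z W\oplus F_\infty\xrightarrow{\ \phi\ }M'\oplus F_\infty\longrightarrow0. \]
Attach to $Y$ countably many free orbits of $(n-1)$-cells, each cell by a constant map, so that $H_{n-1}$ becomes $M'\oplus F_\infty$. Then attach free $n$-cells along the images under $\phi$ of a basis. The result has dimension $n$, is simply connected, and has the homology of $S^n$.

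Suppose that $n=0$. Then $Y$ is empty and $w(x)=-1$ for all $x\neq1$ in $W$. So $|W|\leqslant2$ by (A1), and we add a free $W$-set with two elements.

Suppose that $n=1$. Then $Y$ is a finite set. An element $x\neq1$ of $W$ has no fixed point in $Y$ if $w(x)=1$, and has two otherwise. Let $W^+=\ker w$. The function $d$ vanishes on the nontrivial subgroups of $W^+$. By (A2) and (A3), this group contains neither $C_p\times C_p$ nor $Q_8$, so its Sylow subgroups are cyclic. By (A4), an element of $W^+$ which normalizes a subgroup of odd prime order centralizes it. Hence each Sylow subgroup of $W^+$ is central in its normalizer. By Burnside's transfer theorem $W^+$ is nilpotent, and so it is cyclic.

If $w(x)=-1$, then $x^2\in W^+$ has a fixed point, so $x^2=1$. Thus $W$ acts faithfully and orthogonally on a circle, with $W^+$ as its group of rotations. In this circle and in $Y$, every nontrivial stabilizer is generated by a reflection, and every reflection fixes two points. The two $W$-sets of non-free points therefore have the same marks, so they are isomorphic. Glue the circle to $Y$ along them, which adds only free cells. Then join each remaining point of $Y$ to the circle by an edge, equivariantly.

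\medskip\noindent
\emph{Second case: $d(K)=d(H)$ for some $K>H$.} By (U2) there is a largest such subgroup $\widetilde H$. It is normalized by $N_G(H)$. So
\[ A=X^{\widetilde H}\qquad\text{and}\qquad Y'=\bigcup_{H<K\leqslant\widetilde H}X^K \]
are $W$-subcomplexes of $Y$. By (U1) and Lemmas \ref{equal} and \ref{union}, we have $H_*(Y',A)=0$. The complex $Y'$ has dimension $n$, and the cells of $Y$ outside $Y'$ have dimension at most $n-1$. For each nontrivial subgroup $P/H\leqslant W$ of prime power order, (U3) and Lemma \ref{equal} give
\begin{equation}\label{rel}
H_*(Y^{P/H},A^{P/H})=H_*(X^P,X^{P\widetilde H})=0.
\end{equation}

If $n=0$, then $Y=Y'$ already consists of two points. If $n=1$, then $Y$ is the disjoint union of the graph $Y'\simeq S^1$ and of isolated points. By (\ref{rel}), the group $W$ permutes these points freely. We join each of them to $Y'$ by an edge, equivariantly.

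Suppose that $n\geqslant3$. As before, attach finitely many free cells of dimension at most $n-1$ to make $Y$ $(n-2)$-connected. The group $H_i(Y,A)\cong H_i(Y,Y')$ vanishes for $i\geqslant n$ and is torsion free for $i=n-1$. For $i\leqslant n-1$ it is isomorphic to $\widetilde H_i(Y)$, because $A\simeq S^n$. So $H_n(Y)\cong\Z$, and the only homology of the pair $(Y,A)$ is the lattice $M'=H_{n-1}(Y)$.

Let $S$ be a Sylow subgroup of $W$, and let $\Sigma\subseteq Y$ be the union of the fixed sets of its nontrivial subgroups. By (\ref{rel}) and Lemma \ref{union}, we have $H_*(\Sigma,\Sigma\cap A)=0$. So $M'$ is also the only homology of $C_*(Y,A\cup\Sigma)$, which is a bounded complex of free $\Z S$-modules. It follows that $\tH^*(S,M')=0$. Hence $M'$ is projective and $M'\oplus F_\infty$ is free.

Attach free $(n-1)$-cells by constant maps so that $H_{n-1}$ becomes $M'\oplus F_\infty$, and then free $n$-cells along a basis of this module. The result again has dimension $n$, is simply connected, and has the homology of $S^n$.
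\end{proof}

Together with Proposition \ref{necU} and Corollary \ref{nec}, this proves the second part of Theorem \ref{main}.

\subsection{Invertible $G$-spectra.}

\begin{coro}\label{stable}
For $d\in C(G)$ the following are equivalent:
\begin{enumerate}
\item $d$ is admissible;
\item $d$ is a difference of dimension functions of homotopy representations;
\item $d$ is the dimension function of an invertible $G$-spectrum.
\end{enumerate}
\end{coro}
\begin{proof}
Let $d$ be admissible and let $V$ be the sum of $r$ copies of the regular representation, so that $\dim V^H=r[G:H]$. The function $d'=d+\Dim V$ is admissible by Corollary \ref{nec}. For large $r$ we have $d'(G)\geqslant4$, and $d'(H)>d'(K)$ whenever $H<K$. Then (U1), (U2) and (U3) hold trivially, and Theorem \ref{real} realizes $d'$. So 1 implies 2.

The unreduced suspension of a homotopy representation is a finitely dominated based complex with fixed sets $S^{d(H)}$, up to homotopy. By Theorem \ref{FLM} its suspension spectrum is invertible. So 2 implies 3.

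Finally, write an invertible $G$-spectrum as $S^{-V}\wedge\Sigma^\infty A$, as in Theorem \ref{FLM}. The complex $A$ is $G$-homotopy equivalent to a generalized homotopy representation, say with dimension function $d_A$. The dimension function of the spectrum is $d_A-\Dim(V\oplus\mathbb R)$, which is admissible by Corollary \ref{nec}.
\end{proof}

The group $C_a(G)$ is free abelian. So the first part of Theorem \ref{main} follows from Corollary \ref{stable} and the sequence (\ref{flm}).

\subsection{Examples.}

\begin{ex}
Let $G=A_5$, the case studied in \cite{Krause}. Write $V_4$ for a Sylow $2$-subgroup. The conditions of Definition \ref{adm} reduce to
\begin{align*}
d(1)&=3d(C_2)-2d(V_4),\\
d(V_4)&\equiv d(A_4)\pmod 2,\\
d(1)-d(C_p)&\equiv2\big(d(C_2)-d(D_{2p})\big)\pmod 4\qquad\text{for }p=3,5.
\end{align*}
\end{ex}

\begin{ex}\label{ex36}
Condition (A4) cannot be restricted to sections of prime order. Let $G=E\rtimes\langle g\rangle$, where $E=C_3\times C_3$ and $g$ has order $4$ and acts irreducibly. Put $d(G)=1$, and $d(H)=0$ for $H<G$.

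The only nontrivial maps $w_H$ are those for $H=E$ and $H=E\langle g^2\rangle$, and both are the character of order $2$ of $G$. So (A1) holds. Conditions (A2) and (A3) hold because $G$ has no quotient $C_p\times C_p$ or $Q_8$.

Let $L/H$ have order $3$, and let $x$ normalize $H$ and $L$. Then $\langle L,x\rangle\neq G$, since $G$ has no chief factor of order $3$. So both sides of (A4) are $1$ for this section. However, for the section $E/1$ the left side is $w_1(g)w_E(g)=-1$ and the right side is $1$. Hence $d$ is not the dimension function of an invertible $G$-spectrum.
\end{ex}

\begin{ex}
Hambleton, Pamuk and Yal\c c\i n \cite{HPY} constructed an action of $S_5$ on a finite homotopy sphere whose isotropy groups are cyclic $2$-groups. Let us find all the dimensions of nonempty homotopy representations with such isotropy.

The function $d$ has to vanish outside the cyclic $2$-subgroups. Condition (A2) then concerns only the sections of a Sylow $2$-subgroup. It says that $d$ takes a single value $x$ on the nontrivial cyclic $2$-subgroups, and that $d(1)=3x$. By (A1), the integer $x$ is even. Condition (A4) for $C_5\rtimes C_4$ gives $2^{3x/2}=1$ in $\F_5$, so $8$ divides $x$.

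Conversely, if $x$ is a positive multiple of $8$, then (A1), (A3), (A4) and (U1) are immediate. Up to conjugacy, the only pair $H<K$ with $d(H)=d(K)>0$ is $C_2<C_4$. The normalizer of this $C_2$ is dihedral of order $8$, so $C_4$ is the only cyclic $2$-group properly containing it. Conditions (U2) and (U3) follow. So the dimensions which occur are exactly the numbers $24m-1$ with $m\geqslant1$.
\end{ex}

\end{document}
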